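\documentclass{amsart}
\usepackage{amscd,amssymb}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Syp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\Ffour}{\mathrm{F}_4}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Exotic spheres as orbit spaces]{On exotic spheres as orbit spaces\\ of compact Lie groups}
\author{Claude}
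\date{Autonomous unpublished manuscript}

\begin{abstract}
No exotic sphere is a homogeneous space, and only one is a biquotient.
We show that, nevertheless, every exotic sphere is the orbit space of a free smooth
action of a compact Lie group on a compact Lie group. The main step is an analogue of
Mazur's stable equivalence theorem: tangentially homotopy equivalent closed
$n$-manifolds become diffeomorphic after multiplication with $\SO(N)$, for an explicit
$N$ that depends only on $n$. As a consequence, the question which closed manifolds are
orbit spaces of free actions on compact Lie groups reduces to homotopy theory. We also
show that no single Lie group can take the place of $\SO(N)$ in all dimensions. The proof
rests on a concrete lift of the Kahn--Priddy transfer to the rotation group.
\end{abstract}

\maketitle

\section{Introduction}
An exotic sphere is never a homogeneous space (see \cite{ms}, \cite{borel}).
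Gromoll and Meyer \cite{gm}, however, obtained an exotic $7$-sphere as the orbit space of a
free action of $\Sph^3$ on the Lie group $\Syp(2)$. Their action is by left and right
translations. Totaro \cite{totaro} and Kapovitch and Ziller \cite{kz} proved that no
other exotic sphere is such a biquotient. Further exotic spheres have been
obtained as orbit spaces by replacing $\Syp(2)$ with other principal bundles over spheres
(see \cite{dpr}, \cite{speranca}).

In this paper we keep the Lie group and allow the action to be nonlinear. Hilton and
Roitberg \cite{hr} discovered that Lie groups do carry exotic free actions. The question
is thus the following: \emph{which exotic spheres, and more generally which closed manifolds,
are orbit spaces of free smooth actions of compact Lie groups on compact Lie groups?}

Two closed manifolds $M$ and $M'$ are called \emph{tangentially homotopy equivalent} if
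there is a homotopy equivalence $f:M\to M'$ such that $f^*TM'$ and $TM$ are stably isomorphic.
Mazur \cite{mazur} showed that $M\times\R^N$ and $M'\times\R^N$ are then diffeomorphic
for large $N$. Similarly, the product of a homotopy sphere with a standard sphere of large
dimension is standard (see \cite{hls}, \cite{desapio}). The proofs need a factor
that is highly connected, and no nontrivial compact Lie group is $3$-connected. We show that
rotation groups have the same effect.

Let $\varphi(j)$ be the number of integers $0<i\le j$ with $i\equiv 0,1,2,4 \bmod 8$. We call
an integer $N$ \emph{$n$-admissible} if $N\ge n+3$ and $N$ is divisible by $2^{\varphi(n+1)}$.
For example, $16$ is $7$-admissible, $32$ is $8$-admissible, and $64$ is $9$- and
$10$-admissible. All manifolds and actions are smooth.

\begin{mainthm}
Let $f:M\to M'$ be a tangential homotopy equivalence of closed connected $n$-manifolds and
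let $N$ be $n$-admissible. Then there is a diffeomorphism
\begin{gather*}
  h: M\times\SO(N)\to M'\times\SO(N)
\end{gather*}
such that $\pr_1\circ\, h$ is homotopic to $f\circ\pr_1$.
\end{mainthm}

There is no assumption on the fundamental group or on the Whitehead torsion of~$f$.
The first consequence answers the question above for exotic spheres.

\begin{thm}
\label{spheres}
Let $n\ge2$ and let $N$ be $n$-admissible. Every homotopy $n$-sphere is the orbit space of
a free action of $\SO(n)\times\SO(N)$ on the Lie group $\SO(n+1)\times\SO(N)$.
\end{thm}

The deduction takes only a few lines. A homotopy sphere $\Sigma$ is stably
parallelizable \cite{km}. Hence, any homotopy equivalence $f:\Sigma\to\Sph^n$ is tangential.
Let $P\to\Sigma$ be the pull-back of the principal bundle $\SO(n+1)\to\Sph^n$ by $f$. Pulling
this bundle back by the two homotopic maps $\pr_1\circ\, h$ and $f\circ\pr_1$ we get
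\begin{gather*}
  \SO(n+1)\times\SO(N)\;\cong\; P\times\SO(N).
\end{gather*}
The group $\SO(n)\times\SO(N)$ acts freely on the right hand side with orbit space $\Sigma$.

Note that Theorem\,\ref{spheres} includes Hitchin's spheres \cite{hitchin}, which do not even
admit metrics of positive scalar curvature. For arbitrary manifolds we obtain a criterion that
involves only homotopy theory and the stable tangent bundle.

\begin{thm}
\label{criterion}
A closed connected manifold $M$ is the orbit space of a free action of a compact Lie group on
a compact connected Lie group if and only if there is a principal bundle $P\to M$, with
a compact Lie group as structure group, such that $P$ is stably parallelizable and homotopy
equivalent to a compact connected Lie group.
\end{thm}

\begin{cor}
\label{examples}
The following closed connected manifolds are orbit spaces of this kind:
\begin{enumerate}
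\item all manifolds that are tangentially homotopy equivalent to a biquotient of a compact
connected Lie group;
\item all quotients of homotopy spheres by free actions of compact Lie groups, in particular,
all manifolds that are covered by a homotopy sphere;
\item all manifolds that are homotopy equivalent to a compact rank one symmetric space.
\end{enumerate}
\end{cor}

The Lie group in the Main Theorem has to grow with the dimension. In fact, it has to have
a simple factor of large rank; many small factors do not help.

\begin{thm}
\label{lower}
Let $p$ be an odd prime and $n=2p(p-1)-2$. There is a homotopy $n$-sphere $\Sigma$ such
that $\Sigma\times G$ is not diffeomorphic to $\Sph^n\times G$ for any compact connected
Lie group $G$ whose simple factors all have Coxeter number less than~$p$.
\end{thm}

Thus the rank that is needed in dimension $n$ is at least of order $\sqrt n$ for infinitely
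many $n$, and it is at most exponential in $n$. We do not determine the exact order of growth.

\bigskip

\section{Outline of the proof of the Main Theorem}
\label{outline}
For $n\le1$ there is nothing to prove. Fix $n\ge2$ and an $n$-admissible integer $N$, so that
$N\ge 8$. Set $q=N-1$, fix a base point $o\in\Sph^q$, and regard
\begin{gather*}
  \SO(N)\to\Sph^q,\quad g\mapsto go
\end{gather*}
as a principal $\SO(N-1)$-bundle. The pull-back of this bundle by a map $u$ is denoted
by $u^*\SO(N)$.

General position provides an $h$-cobordism between $M\times\Sph^q$ and $M'\times\Sph^q$.
This $h$-cobordism is usually not compatible with the two projections to $\Sph^q$. Therefore, it
only yields the following twisted version of the Main Theorem.

\begin{lem}
\label{twisted}
In the situation of the Main Theorem there are a smooth map $u:M\times\Sph^q\to\Sph^q$, of
degree one on each sphere $\{s\}\times\Sph^q$, and a diffeomorphism
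\begin{gather*}
  u^*\SO(N)\to M'\times\SO(N)
\end{gather*}
that covers $f:M\to M'$ up to homotopy.
\end{lem}

The map $u$ defines a stable cohomotopy class of $M$, which carries the difference between the
two manifolds. It cannot be deformed to the projection in general. The point is that the
bundle $\SO(N)\to\Sph^q$ does not notice this class.

\begin{thm}
\label{lifting}
Let $X$ be a connected finite complex of dimension at most $n$ and let
$u:X\times\Sph^q\to\Sph^q$ have degree one on each sphere $\{s\}\times\Sph^q$. Then there is a
map $F:X\times\Sph^q\to\SO(N)$ such that $u$ is homotopic to
\begin{gather*}
  (s,x)\mapsto F(s,x)\,x.
\end{gather*}
\end{thm}

\begin{cor}
\label{untwist}
The principal bundles $u^*\SO(N)$ and $X\times\SO(N)$ over $X\times\Sph^q$ are isomorphic.
\end{cor}

\begin{proof}
The map $X\times\SO(N)\to\SO(N)$, $(s,g)\mapsto F(s,go)\,g$ commutes with the right action
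of $\SO(N-1)$ and covers $(s,x)\mapsto F(s,x)\,x$.
\end{proof}

Smooth principal bundles that are isomorphic are smoothly isomorphic. Hence,
Lemma\,\ref{twisted} and Corollary\,\ref{untwist} together imply the Main Theorem.

\smallskip

All the maps $F$ come from one universal example. Write $B_+$ for a space $B$ with a disjoint
base point, and let $t$ denote the transfer of the double covering $\Sph^n\to\RP^n$, viewed as a
stable map from $\RP^n_+$ to $\Sph^0$.

\begin{cons}
\label{universal}
Conjugating the characteristic map $\Sph^q\to\SO(N)$ with Clifford matrices we obtain a map
\begin{gather*}
  \Phi:\RP^n_+\wedge\Sph^q\to\SO(N)
\end{gather*}
and a unit vector $e$ such that the column $\Phi\, e:\RP^n_+\wedge\Sph^q\to\Sph^q$
represents $t$ or $-t$.
\end{cons}

Theorem\,\ref{lifting} then follows from the Kahn--Priddy theorem \cite{kp}, \cite{segal}.
The ingredients of this step are classical. The maps from stunted projective spaces to Stiefel
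manifolds given by reflections, and the periodicity that comes from Clifford modules, are
treated in \cite{james}. The relation between stunted projective spaces and the metastable
homotopy of the rotation groups is due to Barratt and Mahowald \cite{bm}. We need a statement for
families over arbitrary complexes and give a direct construction.

\smallskip

Construction\,\ref{universal} is carried out in section\,\ref{clifford}, and
Theorem\,\ref{lifting} is derived from it in section\,\ref{lifts}.
Section\,\ref{cobordism} contains the proof of Lemma\,\ref{twisted}.
Theorem\,\ref{criterion} and Corollary\,\ref{examples} are proved in section\,\ref{actions},
and Theorem\,\ref{lower} is proved in section\,\ref{small}.

\bigskip

\section{Clifford conjugates of the characteristic map}
\label{clifford}

\subsection{The transfer}
We write $\{A,B\}$ for the group of stable maps between pointed complexes. Let $\tilde B\to B$
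be a double covering of a finite complex. Choose a map $j:\tilde B\to\R^q$ that separates the
two points of each fiber, and view $\Sph^q$ as $\R^q\cup\{\infty\}$. For $b\in B$ take small
disjoint disks around the images of the two points over $b$. Expand each of the open disks radially
to $\R^q$ and send the complement to $\infty$. This defines a map $B_+\wedge\Sph^q\to\Sph^q$.
Its stable class
\begin{gather*}
  t\in\{B_+,\Sph^0\}
\end{gather*}
is independent of all choices and natural in $B$. It is the transfer of the covering followed by
the collapse $\tilde B_+\to\Sph^0$. If $B$ is a point then $t$ has degree two.

\subsection{The map $\Phi$}
Since $N$ is divisible by $2^{\varphi(n+1)}$, the space $\R^N$ is a module over the Clifford
algebra with $n+1$ generators (see \cite{abs}). Equivalently, there is a linear map $v\mapsto C_v$
from $\R^{n+2}$ to the real $N\times N$-matrices such that $C_v$ is orthogonal for all
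$v\in\Sph^{n+1}$.

For $y\in\Sph^q$ let $r_y(z)=z-2\langle z,y\rangle y$ be the reflection in the hyperplane
$y^\perp$. The map $x\mapsto r_xr_o$ is the characteristic map of the bundle $\SO(N+1)\to\Sph^N$
(see \cite{steenrod}). For $v\in\Sph^{n+1}$ and $x\in\Sph^q$ set
\begin{gather*}
  \Phi([v],x)=C_v\,r_xr_o\,C_v^{-1}=r_{C_vx}\,r_{C_vo}.
\end{gather*}
This rotation does not change if $v$ is replaced by $-v$, and it is the identity for $x=o$.
Hence, $\Phi$ is a pointed map $\RP^{n+1}_+\wedge\Sph^q\to\SO(N)$.

The vectors $C_vo$ span a subspace of dimension $n+2<N$. Choose a unit vector $e$
perpendicular to this subspace. Then $r_{C_vo}$ fixes $e$, and the corresponding column of $\Phi$ is
\begin{gather*}
  \kappa([v],x):=\Phi([v],x)\,e=e-2\langle C_vx,e\rangle\,C_vx.
\end{gather*}
We use $e$ as the base point of the target sphere, so that $\kappa$ is a pointed map.
The next lemma completes Construction\,\ref{universal}.

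\begin{lem}
\label{istransfer}
The restriction of $\kappa$ to $\RP^n_+\wedge\Sph^q$ represents $t$ or $-t$.
\end{lem}

\begin{proof}
We have $\kappa([v],x)=-e$ if and only if $C_vx=\pm e$. Thus the preimage of $-e$ in
$\RP^{n+1}\times\Sph^q$ is the image of the embedding
\begin{gather*}
  \Sph^{n+1}\to\RP^{n+1}\times\Sph^q,\quad v\mapsto\bigl([v],C_v^{-1}e\bigr),
\end{gather*}
which projects to $\RP^{n+1}$ as the standard double covering. The points $C_v^{-1}e$ are
perpendicular to $o$. Hence, they lie in the stereographic chart $\Sph^q\setminus\{o\}\cong\R^q$.

The differential of $y\mapsto e-2\langle y,e\rangle y$ at $y=e$ is multiplication by $-2$
on $e^\perp$. Therefore, the differential of $\kappa([v],\cdot\,)$ at $C_v^{-1}e$ is the
isomorphism $w\mapsto-2C_vw$. In particular, $-e$ is a regular value of $\kappa$ and of its
restriction to $\RP^n\times\Sph^q$. With respect to the stereographic chart and a fixed
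basis of $e^\perp$ these differentials form a map
\begin{gather*}
  A:\Sph^{n+1}\to\GL(q,\R).
\end{gather*}
The restriction of $A$ to the equator $\Sph^n$ is null-homotopic, since it extends over
a hemisphere. Consequently, the preimage of $-e$ in $\RP^n\times\R^q$ is the double covering
$\Sph^n$, and its normal framing is homotopic to a constant frame of the factor $\R^q$. Up to the
orientation of this frame, this is the framed submanifold that belongs to the map defining $t$.
The claim follows from the Pontryagin--Thom construction.
\end{proof}

\bigskip

\section{Lifting families of selfmaps of the sphere}
\label{lifts}
The transfers of the coverings $\Sph^m\to\RP^m$ are the restrictions of a stable map $t$ from
$\RP^\infty_+$ to $\Sph^0$. Stably, $\RP^\infty_+$ splits as $\RP^\infty\vee\Sph^0$. Let $\lambda$
be the restriction of $t$ to the first summand. Write $Q=\Omega^\infty\Sigma^\infty$.

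\begin{thm}[Kahn--Priddy, see \cite{kp}, \cite{segal}]
\label{kahnpriddy}
After localization at the prime $2$, the map $Q\RP^\infty\to Q_0\Sph^0$ that $\lambda$ induces to
the component of the base point of $Q\Sph^0$ has a right homotopy inverse.
\end{thm}

Now let $X$ be a connected finite complex of dimension at most $n$, with a base point. Then
\begin{gather*}
  \{X_+,\Sph^0\}=\Z\oplus\{X,\Sph^0\}.
\end{gather*}
The first summand records the degree. The second summand is a finite group because the positive
stable stems are finite.

\begin{lem}
\label{onto}
For every $z\in\{X,\Sph^0\}$ there is a pointed map
\begin{gather*}
  g:X_+\wedge\Sph^q\to\RP^n_+\wedge\Sph^q
\end{gather*}
such that $\kappa\circ g$ represents $z$.
\end{lem}

\begin{proof}
Consider the homomorphism $t_*:\{X,\RP^\infty_+\}\to\{X,\Sph^0\}$. By Theorem\,\ref{kahnpriddy}
its cokernel has odd order. The cokernel is also annihilated by $2$, since $t$ has degree two on
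the summand $\Sph^0$. Hence, $t_*$ is onto. By cellular approximation we can replace $\RP^\infty$
with $\RP^n$. Lemma\,\ref{istransfer} now shows that $z$ is the composition of $\kappa$ with a
stable map from $X_+$ to $\RP^n_+$. The space $\RP^n_+\wedge\Sph^q$ is $(q-1)$-connected and
\begin{gather}
\label{range}
  \dim(X_+\wedge\Sph^q)\le n+q\le 2q-2.
\end{gather}
By Freudenthal's theorem the stable map is represented by a map $g$ as required.
\end{proof}

\begin{proof}[Proof of Theorem\,\ref{lifting}]
Since $n\le q-2$, the homotopy classes of maps $X\times\Sph^q\to\Sph^q$ correspond bijectively to
the homotopy classes of maps from the quotient $X_+\wedge\Sph^q$ to $\Sph^q$. By \eqref{range} these
correspond bijectively to the elements of $\{X_+,\Sph^0\}$. The class of $u$ has the form $1+z$
with $z\in\{X,\Sph^0\}$. Let $g$ be the map that Lemma\,\ref{onto} provides for~$z$.

Split $\Sph^q$ into two closed hemispheres $D_1$ and $D_2$ with $o$ on their common boundary.
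Choose selfmaps $c_1$ and $c_2$ of $\Sph^q$ of degree one such that $c_1(D_2)=\{o\}$ and
$c_2(D_1)=\{e\}$. Set
\begin{gather*}
  F(s,x)=\Phi\bigl(g(s,c_1(x))\bigr).
\end{gather*}
Note that $F(s,x)$ is the identity for $x\in D_2$. Since $c_2$ is homotopic to the identity,
the map $(s,x)\mapsto F(s,x)\,x$ is homotopic to
\begin{gather*}
  (s,x)\mapsto F(s,x)\,c_2(x)=
  \begin{cases}
    \kappa\bigl(g(s,c_1(x))\bigr), & \text{for $x\in D_1$,}\\
    c_2(x), & \text{for $x\in D_2$.}
  \end{cases}
\end{gather*}
Both expressions equal $e$ on the equator. Hence, this map is the sum, formed in the sphere
coordinate, of a representative of $z$ and a representative of $1$. It is therefore homotopic
to $u$.
\end{proof}

\bigskip

\section{The $h$-cobordism and its torsion}
\label{cobordism}
The first half of the proof of Lemma\,\ref{twisted} is the standard argument behind Mazur's theorem
(see \cite{mazur}, \cite{milnor}). For the second half we need that Whitehead torsion disappears in
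principal $\Sph^3$-bundles. This is a special case of a theorem of Anderson \cite{anderson}; we
include the short argument.

\begin{lem}
\label{torsion}
Let $(Y,Y_0)$ be a finite simplicial pair such that $Y$ is connected and $Y_0\to Y$ is a homotopy
equivalence. Let $P\to Y$ be a principal $\Sph^3$-bundle and $P_0$ its restriction to $Y_0$.
Then $\tau(P,P_0)=0$.
\end{lem}

\begin{proof}
Let $D\to Y$ be the associated oriented $4$-disk bundle and $D_0$ its restriction to $Y_0$.
All these spaces have the same fundamental group $\pi$. The disk bundles collapse to their zero
sections, so $\tau(D,D_0)=\tau(Y,Y_0)$. The pair $(D,P\cup D_0)$ has one cell of dimension $i+4$
for each $i$-cell of $(Y,Y_0)$. Its based chain complex over $\Z[\pi]$ is that of $(Y,Y_0)$, shifted
by four. Hence, it also has torsion $\tau(Y,Y_0)$. The short exact sequence of based acyclic complexes
\begin{gather*}
  0\to C_*(P,P_0)\to C_*(D,D_0)\to C_*(D,P\cup D_0)\to0
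\end{gather*}
and the additivity of torsion yield the claim.
\end{proof}

\begin{proof}[Proof of Lemma\,\ref{twisted}]
Since $N>n$, the map $s\mapsto(f(s),0)$ is homotopic to an embedding of $M$ into the interior of
$M'\times D^N$. The normal bundle is stably trivial because $f$ is tangential. Its rank exceeds
$n$, so it is trivial. Let $T\cong M\times D^N$ be a closed tubular neighborhood and let $W$ be
the closure of its complement in $M'\times D^N$. The boundary of $W$ consists of
\begin{gather*}
  \partial_0W\cong M\times\Sph^q\quad\text{and}\quad\partial_1W=M'\times\Sph^q.
\end{gather*}
Since $N\ge3$, the inclusions of $\partial_0W$, $\partial_1W$, and $W$ into $M'\times D^N$ induce
isomorphisms on the fundamental group $\pi$. By excision,
\begin{gather*}
  H_*(W,\partial_0W;\Z[\pi])=H_*(M'\times D^N,T;\Z[\pi])=0.
\end{gather*}
By duality the same holds for $\partial_1W$. Hence, $W$ is an $h$-cobordism.

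In particular, the projection $\partial_1W\to\Sph^q$ extends to a smooth map $U:W\to\Sph^q$.
Let $u$ be the restriction of $U$ to $\partial_0W$. Since $q>n$, both groups $H_q(\partial_iW)$
are infinite cyclic and generated by the sphere factors. Hence, $u$ has degree $\pm1$ on the
spheres $\{s\}\times\Sph^q$. After changing the trivialization of $T$ by a reflection, if necessary,
the degree is one.

The manifold $\hat W=U^*\SO(N)$ is an $h$-cobordism between $u^*\SO(N)$ and $M'\times\SO(N)$.
Choose a subgroup $\Sph^3=\SU(2)\subset\SO(N-1)$. Then $\hat W$ is a principal $\Sph^3$-bundle
over $\hat W/\Sph^3$. The latter is a fiber bundle over $W$ and thus again an $h$-cobordism. By
Lemma\,\ref{torsion} the torsion of $\hat W$ vanishes. Since $\dim\hat W\ge6$, the $s$-cobordism
theorem shows that $\hat W$ is a product.

The resulting diffeomorphism $u^*\SO(N)\to M'\times\SO(N)$ is homotopic in $\hat W$ to the
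inclusion. Composing this homotopy with the projections $\hat W\to W\to M'$ we see that the
diffeomorphism covers $f$ up to homotopy.
\end{proof}

This concludes the proof of the Main Theorem.

\begin{rem}
The domain of $\Phi$ is simply connected. Hence, $\Phi$ and all the maps $F$ lift to $\Spin(N)$.
The same proof therefore shows that $M\times\Spin(N)$ is diffeomorphic to $M'\times\Spin(N)$.
\end{rem}

\bigskip

\section{Exotic free actions on compact Lie groups}
\label{actions}
We repeatedly use that the vertical tangent bundle of a principal bundle $\varpi:P\to M$ is trivial.
Thus $P$ is stably parallelizable if and only if $\varpi^*TM$ is stably trivial.

\begin{proof}[Proof of Theorem\,\ref{criterion}]
If $M$ is the orbit space of a free action on $G$, take $P=G$. Conversely, let $P\to M$ be a
principal $K$-bundle such that $P$ is stably parallelizable and homotopy equivalent to the compact
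connected Lie group $G$. Then $P$ and $G$ have the same dimension $d$ and every homotopy equivalence
between them is tangential. For $d$-admissible $N$ the Main Theorem yields
\begin{gather*}
  P\times\SO(N)\;\cong\;G\times\SO(N).
\end{gather*}
The group $K\times\SO(N)$ acts freely on the left hand side with orbit space $M$.
\end{proof}

\begin{proof}[Proof of Corollary\,\ref{examples}]
In each case we exhibit a principal bundle $P\to M$ as in Theorem\,\ref{criterion}.

(1) Let $G\to B$ be the principal bundle that defines the biquotient, let $f:M\to B$ be a
tangential homotopy equivalence, and set $P=f^*G$. Then $P$ is homotopy equivalent to $G$.
The pull-back of $TB$ to $G$ is stably trivial, and hence so is the pull-back of $TM$ to $P$.

(2) Let the compact Lie group $H$ act freely on the homotopy $m$-sphere $\Sigma$. We may assume
that $m\ge2$. Choose an invariant Riemannian metric. Then $H\times\Or(m)$ acts freely on the
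orthonormal frame bundle with orbit space $\Sigma/H$. Let $P$ be one of the two components of the
frame bundle and let $K$ be its stabilizer. Then $P\to\Sigma/H$ is a principal $K$-bundle, and $P$
is parallelizable. A homotopy equivalence $\Sigma\to\Sph^m$ is covered by an isomorphism of the
tangent bundles (see \cite{rp}). Hence, $P$ is homotopy equivalent to $\SO(m+1)$.

(3) If $M$ is homotopy equivalent to $\RP^m$, $\CP^m$, or $\HP^m$, the total space of the pulled back
Hopf bundle is a homotopy sphere. These manifolds and the homotopy spheres are thus covered by (2).
Now let $f:M\to\OP^2$ be a homotopy equivalence and let $P$ be the pull-back of the principal
$\Spin(9)$-bundle $\Ffour\to\OP^2$. Set
\begin{gather*}
  y=[T\OP^2]-16\in\widetilde{\KO}(\OP^2).
\end{gather*}
The normal bundle of a projective line $\Sph^8\subset\OP^2$ is the Hopf bundle. Hence, $y$ restricts
to a generator of $\widetilde{\KO}(\Sph^8)$. The square of a generator of $H^8(\OP^2)$ generates
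$H^{16}(\OP^2)$. By Bott periodicity, $y^2$ therefore generates the image of
$\widetilde{\KO}(\Sph^{16})$, and so $y$ and $y^2$ generate $\widetilde{\KO}(\OP^2)$.
The pull-back of $y$ to $\Ffour$ vanishes because $\Ffour$ is parallelizable. Hence, every vector
bundle over $M$ becomes stably trivial over $P$. In particular, this holds for $TM$.
\end{proof}

\bigskip

\section{Lie groups with small simple factors}
\label{small}
In this section $p$ is an odd prime and $n=2p(p-1)-2$. We use the following known facts.

\begin{thm}[Toda, see \cite{toda}, \cite{todasusp}]
\label{todathm}
The $p$-primary component of the stable stem $\pi_n^s$ is cyclic of order $p$, generated by an
element $\beta_1$. Moreover:
\begin{enumerate}
\item every product of two $p$-primary elements of positive degrees that lies in $\pi_n^s$ is zero;
\item the stabilization $\pi_{n+m}(\Sph^m)\to\pi_n^s$ vanishes on the $p$-primary component for
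all $m\le2p-2$.
\end{enumerate}
\end{thm}

In (2) the case of even $m$ follows from the case of odd $m$, since $p$-locally $\pi_*(\Sph^{2k})$ is
generated by suspensions and by compositions with the Whitehead square \cite{serre}.

\begin{thm}[Serre \cite{serre}, Kumpel \cite{kumpel}]
\label{regular}
A simply connected compact simple Lie group with Coxeter number $c\le p$ is $p$-locally equivalent to a
product of spheres of odd dimensions at most $2c-1$.
\end{thm}

\begin{proof}[Proof of Theorem\,\ref{lower}]
Since $\beta_1$ has odd order, it is represented by a framed homotopy sphere $\Sigma$ (see \cite{km}).
The image of $J$ in the even degree $n$ is a $2$-group. Hence, the class of $\Sigma$ is $p$-locally
nonzero for every framing.

Suppose that there is a diffeomorphism $\Sph^n\times G\to\Sigma\times G$. Let $m$ be the order of the
torsion subgroup of $\pi_1(G)$. The subgroup $m\cdot\pi_1(G)$ is characteristic, torsion free, and of
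finite index. The diffeomorphism lifts to the corresponding coverings. We may thus assume that $\pi_1(G)$
is torsion free. As a manifold, $G$ is then a product $G_1\times\dots\times G_l$ of circles and
simply connected simple groups with Coxeter numbers less than $p$. A simple group with Coxeter number $c$
has rank at most $c-1$ and dimension $(c+1)$ times its rank. Hence,
\begin{gather}
\label{dimbound}
  \dim G_k\le p(p-2)<n\quad\text{for all $k$.}
\end{gather}

The second component $u:\Sph^n\times G\to G$ of the diffeomorphism is a submersion with
fiber $\Sigma$. Give $\Sph^n$ its bounding stable framing and the $G_k$ their left invariant framings.
Set $d=\dim G$. The product framing defines a fundamental class
\begin{gather*}
  z=[\Sph^n]\times[G_1]\times\dots\times[G_l]\in\pi^s_{n+d}\bigl((\Sph^n\times G)_+\bigr).
\end{gather*}
Let $\omega$ be the stable cohomotopy class of a map $G\to\Sph^d$ of degree one. By the Pontryagin--Thom
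construction, $\langle u^*\omega,z\rangle\in\pi_n^s$ is the class of $\Sigma$ with some framing. We obtain a
contradiction by showing that this class vanishes $p$-locally.

From now on everything is localized at $p$. By Theorem\,\ref{regular} the group $G$ is equivalent to a product
$\Sph^{d_1}\times\dots\times\Sph^{d_r}$ with odd $d_i\le2p-3$, compatibly with the decomposition into the
$G_k$. Set $d_0=n$, and let $x_i$ be the stable cohomotopy class of the projection to $\Sph^{d_i}$.
We have $x_i^2=0$. The products $x_I$ with $I\subset\{0,\dots,r\}$ form a basis of the stable cohomotopy of
$\Sph^n\times G$ over $\pi_*^s$, and $\omega$ is a unit multiple of $x_1\cdots x_r$. For $i\ge1$ write
\begin{gather*}
  u^*x_i=\sum_Ic_{i,I}\,x_I,\qquad c_{i,I}\in\pi_*^s.
\end{gather*}
The splitting of a product of spheres that is given by the $x_I$ exists after one suspension. Hence, each
coefficient $c_{i,I}$ is the stabilization of an element of $\pi_*(\Sph^{d_i+1})$. By
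Theorem\,\ref{todathm}\,(2) all coefficients of degree $n$ vanish.

The class $\langle u^*\omega,z\rangle$ is a linear combination of products of total degree $n$. The factors
of these products are coefficients $c_{i,I}$, values of monomials on the classes $[G_k]$, and the numbers
$\langle1,[\Sph^n]\rangle=0$ and $\langle x_0,[\Sph^n]\rangle=1$. By Theorem\,\ref{todathm}\,(1) such a product
can be nonzero only if one of its factors has degree $n$. This factor is not a coefficient $c_{i,I}$, as we have
just seen. It is not a value on $[G_k]$ either, since such a value has degree at most $\dim G_k$, which is less
than $n$ by \eqref{dimbound}. Hence, $\langle u^*\omega,z\rangle=0$.
\end{proof}

\bigskip

\end{document}
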